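# A continuous deconfinement transition for compact electrodynamics in 2+1 dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $U(1)$ lattice gauge theory on $\mathbb Z^2\times\mathbb Z_N$, with the Wilson or the Villain action, and its dual height function on a slab. For every $N$ there is a coupling $\beta_c$ with the following properties.

- **Sharpness:** For $\beta<\beta_c$, the string tension is positive and the covariance of the height function decays exponentially.
- **Deconfinement at the transition point:** For $\beta\ge\beta_c$, the string tension is zero and the height function is rough.
- **Continuity:** As $\beta\uparrow\beta_c$, the string tension tends to zero and the correlation length diverges.

Continuity is the hypothesis under which Svetitsky and Yaffe predicted the critical behaviour of this model. Our method also gives exponential decay throughout the localised phase of the finite-range discrete Gaussian models.

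## 1. Introduction

### 1.1. Preface

Polyakov [Pol77] argued that monopoles make compact electrodynamics in three dimensions confine at every coupling. This was proved by Göpfert and Mack [GM82] for the Villain action, and recently by Tomar [Tom26] for the Wilson action.

At positive temperature the third direction is a cycle of length $N$, and confinement is lost at weak coupling [Par81]. Svetitsky and Yaffe [SY82] predicted that a *continuous* deconfinement transition belongs to the universality class of a spin model with the symmetry of the centre of the gauge group. Here this means a Berezinskii–Kosterlitz–Thouless (BKT) transition. Simulations support the prediction [BCGP15, CNPV19], but to our knowledge its hypothesis has not been proved for any $N\geq2$. We address three questions.

- Q1. Does the string tension tend to zero at the transition, or does it jump?
- Q2. Is the dual field massive exactly when charges are confined?
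- Q3. To which phase does the transition point belong?

Theorems 1–3 answer them for every $N$ and for both actions. We do not establish the finer BKT predictions, namely a power law for Polyakov loops with critical exponent $1/4$ and an essential singularity. Nor do we study the regularity of the free energy.

### 1.2. Definitions and main results

#### 1.2.1. The gauge theory and its dual

**Definition 1.1 (Actions).** For $\beta>0$ and $n\in\mathbb Z$, let $W(n)=W_\beta(n)$ denote either
$$e^{-\beta}I_n(\beta)\quad\text{(Wilson)}\qquad\text{or}\qquad(2\pi\beta)^{-1/2}e^{-n^2/2\beta}\quad\text{(Villain)}.$$
The *plaquette weight* is $\hat W(\theta):=\sum_nW(n)e^{in\theta}>0$. In the Wilson case it equals $e^{\beta(\cos\theta-1)}$.

**Definition 1.2 (String tension).** Fix $N\ge2$ and a rectangle $\Lambda\subset\mathbb Z^2$. Place angles on the edges of $\Lambda\times\mathbb Z_N$, with density proportional to $\prod_p\hat W(\theta_p)$, where $\theta_p$ is the sum of the angles around the plaquette $p$. The *Polyakov loop* $P_x$ is the product of $e^{i\theta_e}$ around $\{x\}\times\mathbb Z_N$. Set
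$$G(r):=\lim_{\Lambda\uparrow\mathbb Z^2}\langle P_0\bar P_{(r,0)}\rangle_\Lambda,\qquad\sigma(\beta):=\liminf_{r\to\infty}-\tfrac1r\log G(r).$$

**Definition 1.3 (Height functions on slabs).** Let $T$ be a finite connected multigraph. The *slab* is the product graph $\mathbb Z^2\times T$. Distances are measured in the supremum norm on $\mathbb Z^2$, and subsets of $\mathbb Z^2$ are identified with their product with $T$. Give $h:\mathbb Z^2\times T\to\mathbb Z$ the weight $\prod_eW(\nabla_eh)/W(0)$.

- For a finite vertex set $D$, the measure $\mu_D$ is the resulting law on functions which vanish off $D$.
- For a box $\Lambda$, the *free* measure $\mathbb P_\Lambda$ uses only the edges inside $\Lambda$. It is a law on functions modulo an additive integer.

Let $t_r$ equal $1$ on the edges from $(j,0)$ to $(j,1)$ for $0\le j<r$, in every layer, and $0$ elsewhere. Write
$$Z_D(t):=\sum_{h=0\text{ off }D}\ \prod_e\frac{W(\nabla_eh+t_e)}{W(0)},\qquad G_D(r):=\frac{Z_D(t_r)}{Z_D(0)}.$$
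This ratio increases with $D$ (Corollary 2.2). We call its limit $G(r)$, and define $\sigma$ as before.

If $T$ is the cycle of length $N$, the two definitions of $G$ agree. Indeed, expand each plaquette weight in its Fourier series and integrate the angles. This leaves a sum over integer $2$-chains with prescribed boundary. Every $2$-cycle in the solid torus $\Lambda\times\mathbb Z_N$ bounds a unique $3$-chain, which is the height function. From now on $T$ is arbitrary.

**Definition 1.4 (Effective temperature).** Fix a layer $o\in T$. For an interval $I\subset\mathbb Z^2$, let $h(I)$ be the average of $h$ over $I\times\{o\}$. Let $\Lambda_L$ be the square of side $L$, and set
$$a_L:=\operatorname{Var}_{\Lambda_L}\big[h(\text{right side})-h(\text{left side})\big],\qquad a(\beta):=\lim_{L\to\infty}a_L.$$
The limit exists by Lemma 2.3. Define $\beta_c:=\sup\{\beta:a(\beta)=0\}$.

#### 1.2.2. Sharpness

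**Theorem 1 (The confined phase is massive).** *We have $\beta_c>0$. For $\beta<\beta_c$ there are $c,C>0$ such that, for every $D$,*
$$\mu_D[|h_x|>s]\le Ce^{-cs},\qquad0\le\mu_D[h_xh_y]\le Ce^{-c|x-y|},\qquad G(r)\le Ce^{-cr}.$$
*The measures $\mu_D$ converge to a translation-invariant measure $\mu$ as $D$ exhausts the slab.*

#### 1.2.3. Deconfinement at the transition point

**Theorem 2 (The deconfined phase is massless).** *We have $\beta_c<\infty$. For $\beta\ge\beta_c$, all of the following hold.*

1. *For $x,y$ in the same layer with $|x-y|\ge2$,*
$$c\log|x-y|\le\lim_{\Lambda\uparrow\mathbb Z^2}\operatorname{Var}_\Lambda[h_x-h_y]\le C\log|x-y|.$$
2. *As $D$ exhausts the slab, $\mu_D[h_x=0]\to0$ and $\mu_D[h_x^2]\to\infty$.*
3. *We have $G(r)=e^{-o(r)}$. In particular, $\sigma(\beta)=0$.*

#### 1.2.4. Continuity

For $\beta<\beta_c$, define the *correlation length* by $\xi(\beta)^{-1}:=\limsup_r-\frac1r\log\mu[h_{(0,0)}h_{(r,0)}]$, with both heights in layer $o$.

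**Theorem 3 (The transition is continuous).** *As $\beta\uparrow\beta_c$, we have $\sigma(\beta)\to0$ and $\xi(\beta)\to\infty$.*

### 1.3. Generalisations

Let $J\subset\mathbb Z^2\setminus\{0\}$ be a finite set which contains the nearest neighbours and has the symmetries of the square. The *finite-range discrete Gaussian model* [BPR24] is the Villain height function on $\mathbb Z^2$ in which $x$ and $y$ are joined whenever $y-x\in J$.

**Theorem 4 (Sharpness for finite-range interactions).** *For every such $J$ and every $\beta$, if $\sup_D\mu_D[h_0^2]<\infty$, then $0\le\mu_D[h_xh_y]\le Ce^{-c|x-y|}$ uniformly in $D$.*

### 1.4. Developments in the field

#### 1.4.1. Planar height functions

When $T$ is a single vertex, the model is dual to the XY or Villain spin model. Fröhlich and Spencer [FS81] proved that it has a transition; see also [Lam22a, AHPS21, EL23]. Lammers [Lam22b] proved that localisation implies exponential decay. He also used a finite-size criterion to show that the transition point is delocalised, as we do here. His proof needs the fact that a high path and a low path cannot cross, which is false on a slab.

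#### 1.4.2. Non-planar height functions

Delocalisation at high temperature without planarity is studied in [BPR24, DEG26]. The closest work is [OAI26], on the models of Theorem 4. It introduces the free-box coefficient on which Definition 1.4 is modelled. It shows that the variance is bounded when this coefficient vanishes, and that the field otherwise has a Gaussian scaling limit, including at the threshold. Theorem 4 strengthens the first conclusion to exponential decay. Theorems 1–3 treat slabs, the non-Gaussian Wilson weights and the string tension, and their proofs do not rely on [OAI26].

#### 1.4.3. Gauge theories

Borgs and Seiler [BS83] compared the confinement criteria at positive temperature, and proved deconfinement in three or more spatial dimensions. The area laws of [GM82, Tom26] concern $N=\infty$.

### 1.5. A locking lemma

A *flow* $F$ is an antisymmetric function on the oriented edges of the slab. Its *divergence* $f$ is defined by $\langle F,\nabla h\rangle=\langle f,h\rangle$.

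**Lemma 5 (Locking lemma).** *The set $\{\beta:a(\beta)=0\}$ is open, contains all small $\beta$, and does not depend on the layer $o$. For each $\beta$ in this set there are $L,c_0,C$ such that*
$$\log\mathbb E_\Lambda\,e^{\langle f,h\rangle}\le C\|f\|_2^2\tag{1}$$
*whenever $\Lambda$ is a square with side a multiple of $L$, and $f$ is the divergence of a flow in $\Lambda$ with $\|F\|_\infty\le c_0$.*

The condition $a=0$ says only that large boxes are stiff. The lemma is proved by showing that stiff boxes lock to the integers. Since $a$ is nondecreasing in $\beta$ (Corollary 2.2), it follows that
$$a(\beta)=0\iff\beta<\beta_c.$$

### 1.6. Proof organisation

- **Part 1** deduces Theorems 1–3 from Lemma 5. Section 2 collects tools, Section 3 treats $a=0$, and Sections 4–5 treat $a>0$.
- **Part 2** proves Lemma 5. Section 6 derives a finite-size criterion, and Section 7 deduces (1) from it.
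- **Part 3** proves Theorem 4.

For use in Part 3, Sections 2, 3, 6 and 7 allow the additional edges given by a set $J$ in each layer. The one exception is Proposition 3.3. We write $\rho$ for the range of the edges, so that $\rho=1$ on the slab. Flows never use the additional edges. Constants may depend on $\beta$ and on the graph.

# Part 1. Proof of the main results

## 2. Comparison inequalities and sign clusters

### 2.1. The weights

We use three properties of $W$.

- **(W1)** $W(n)/W(0)=\int e^{-tn^2/2}\,\nu(dt)$ for a probability measure $\nu$ on $(0,\infty)$. For the Wilson action this is due to Hartman and Watson [HW74].
- **(W2)** $W$ is log-concave, has all exponential moments, and satisfies $W(1)<W(0)$. Hence $W(u+v)/W(u-v)\le e^{-c\min(u,v)}$ for $u,v\ge0$.
- **(W3)** For each integer $u\ge0$, the function $n\mapsto W_\beta(u+|n|)$ is a positive mixture of the functions $W_s$ with $s\le\beta$. Indeed, $W_\beta$ is the transition kernel of continuous-time simple random walk or of Brownian motion. Decompose a path from $u$ to $-|n|$ at its first visit to $0$.

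### 2.2. Comparison inequalities

The following lemma is due to Regev and Stephens-Davidowitz [RS17] in the Gaussian case, and the extension to mixtures follows [AHPS21]. We include the proof, which uses Ginibre's duplicated variables [Gin70].

**Lemma 2.1.** *Let $\ell_i$ be finitely many integer linear forms on $\mathbb Z^m$, and let $W_i$ satisfy (W1)–(W2). Let $Q$ be a nonnegative quadratic form, possibly infinite off a subspace, with $Q+\sum\ell_i^2$ positive definite. Give $x\in\mathbb Z^m$ the weight $e^{-Q(x)}\prod_iW_i(\ell_i(x))$. For every real linear form $X$:*

- *$\mathbb Ee^X$ and $\mathbb EX^2$ are nonincreasing in $Q$;*
- *$\mathbb E\cos X$ is nonnegative and nondecreasing in $Q$.*

*Proof.* Suppose first that all weights are Gaussian. Nonnegativity follows from Poisson summation. Take independent copies $x,x'$. Given their common class modulo $2$, the vectors $s=x+x'$ and $d=x-x'$ are independent and identically distributed. For a linear form $Y$, therefore,
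$$\operatorname{Cov}[\cosh X,Y^2]=\mathbb E\Big[\sinh\tfrac{X(s)}2\,Y(s)\cdot\sinh\tfrac{X(d)}2\,Y(d)\Big]\ge0.$$
In the same way, $\operatorname{Cov}[X^2,Y^2]\ge0$ and $\operatorname{Cov}[\cos X,Y^2]\le0$.

In general, use (W1) to introduce variables $t_i$, given which the weights are Gaussian. Their density with respect to the product measure is log-supermodular, because $\operatorname{Cov}[\ell_i^2,\ell_j^2\mid t]\ge0$. The conditional means of $\cosh X$, $Y^2$ and $-\cos X$ decrease in $t$. By the FKG inequality, the three covariances keep their signs.

The derivative of an expectation in the direction $Q+sY^2$ is minus its covariance with $Y^2$. Infinite values of $Q$ are obtained as limits. ∎

Write $n=\nabla h$. Under $\mu_D$ or $\mathbb P_\Lambda$, the law of $n$ is that of independent variables with weight $W$, conditioned to lie in a linear subspace. Dropping constraints decreases $Q$.

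**Corollary 2.2.** *Statements (a) and (b) hold for every such conditioned law.*

- **(a)** *$\operatorname{Var}\langle F,n\rangle\le C\|F\|_2^2$. If $\|F\|_\infty\le K$, then $\log\mathbb Ee^{\langle F,n\rangle}\le C_K\|F\|_2^2$.*
- **(b)** *Suppose that $n$ is a gradient on each of several disjoint boxes. The variance and the Laplace transform of $\langle F,n\rangle$ increase if the boxes are given independent free fields and all other edges are made independent.*
- **(c)** *Enlarging $D$, or increasing $\beta$ on some edges, increases variances and decreases $\mu_D[h_x=0]$. The law of $h_x$ is maximal at $0$. The ratio $G_D(r)$ increases with $D$.*

*Proof.* For (a) and (b), drop constraints.

For the Villain action, increasing $\beta$ decreases a quadratic form. For the Wilson action, $W_{\beta+\delta}=W_\beta*W_\delta$. Thus we may write $n_e=n_e'+n_e''$, and recover $W_\beta$ by imposing $n_e''=0$. The statements on the law of $h_x$ follow by Fourier inversion.

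Finally, add an integer variable $k$, with weight $e^{-Ak^2}Z_D(kt_r)$. Then $\mathbb Ek^2$ increases with $D$, and $\mathbb Ek^2\sim2e^{-A}G_D(r)$ as $A\to\infty$. ∎

In a square, $h_x-h_y=\langle F,n\rangle$ for a bounded flow with $\|F\|_2^2\le C\log(2+|x-y|)$. Together with (a), this gives the upper bound in Theorem 2.1.

**Lemma 2.3.** *Let $O$ be a local linear function of $n$, with translates $O_x$. Let $\mathbb L$ be $\mathbb Z^2$ or its even sublattice, and let $k\in\mathbb R^2$. Then*
$$\frac1{|U|}\,\mathbb E_U\Big|\sum_{x\in\mathbb L}e^{ik\cdot x}O_x\Big|^2$$
*converges as both sides of the rectangle $U\subset\mathbb Z^2$ tend to infinity. The sum runs over the translates supported in $U$. The limit is the same for axis-parallel and for diagonal rectangles.*

*Proof.* Fill $U$ with disjoint $\mathbb L$-translates of a rectangle $U'$. Apply (b) to the terms supported in these translates, and (a) to the other terms. The proportion of other terms tends to zero as first $U$ and then $U'$ grows. Hence the upper limit over $U$ is at most the lower limit over $U'$. ∎

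Taking $k=0$ and $O$ a horizontal gradient in layer $o$ shows that $a_L$ converges.

### 2.3. Sign clusters

We use the Fortuin–Kasteleyn (FK) representation of the signs, as in [She05, LO24, Lam22b]. Given $h$, open each edge $e=xy$ independently with probability
$$p_e:=1-\frac{W(|h_x|+|h_y|)}{W(h_x-h_y)}.$$
This is zero unless $h_xh_y>0$, in which case it is at least $p_0:=1-W(2)/W(0)>0$. Call the resulting percolation $\omega$.

A closed edge has weight $W(|h_x|+|h_y|)$, whatever the signs. An open edge forces the signs to agree. This has two consequences.

- Given $(|h|,\omega)$, the clusters on which $h\ne0$ have independent uniform signs.
- Given $|h|$, the law of $\omega$ is an FK-Ising measure on $\{h\neq0\}$. Conditionally on all other edges, $e$ is open with probability between $\bar p_e/2$ and $\bar p_e$, where $\bar p_e$ is the value of $p_e$ for equal signs.

## 3. Exponential decay in the confined regime (Theorem 1)

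Assume that $a=0$, and let $L,c_0$ be as in Lemma 5. Call $\sum_{x\in K}|h_x|$ the *mass* of a set $K$. Inequality (1) will exclude long clusters of large mass. The next lemma excludes long clusters of small mass.

Fix $A\geq1$, a vertex $y$ and $R\ge\rho$, and set $j_*:=\lfloor R/\rho\rfloor$. Let $B_j$ be the ball of radius $j\rho$ about $y$, and $K_j$ the cluster of $y$ formed by the edges inside $B_j$. Call $y$ *thin* if $K_{j_*}$ has mass at most $AR$ and, for every $j<j_*$, an open edge leaves $B_j$ from $K_j$.

**Lemma 3.1 (Thin clusters are unlikely).** *Conditionally on $|h|$ and on the edges not inside $B_{j_*}$, the vertex $y$ is thin with probability at most $C_Ae^{-c_AR}$.*

*Proof.* We may assume that $h_y\ne0$. At step $j$ we know the edges inside $B_j$, and we reveal those inside $B_{j+1}$. Let $m_j$ be the mass of $K_j\setminus B_{j-1}$, and call step $j$ *light* if $m_j\le8A\rho$. At a light step, boundedly many edges leave $B_j$ from $K_j$. Set $M:=16A\rho/p_0$. There are two types of light step.

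1. All these edges end at vertices with $|h|\le M$. Then they are all closed with conditional probability at least some $\delta(A)>0$.
2. One of them ends at a vertex with $|h|>M$. It is open with conditional probability at least $p_0/2$. In that case $m_{j+1}>M$, and we record a success.

If $y$ is thin, then $\sum_jm_j\le2A\rho j_*$. So at least $3j_*/4$ steps are light, and there are at most $p_0j_*/8$ successes. Either the cluster survives $j_*/4$ steps of the first type, or there are $j_*/2$ steps of the second type with at most $p_0j_*/8$ successes. Both events are exponentially unlikely. ∎

**Proposition 3.2.** *The cluster $K$ of any vertex $x$ satisfies $\mu_D[\operatorname{diam}K\ge s]\le Ce^{-cs}$, uniformly in $D$.*

*Proof.* Tile the plane with squares $Q_i$ of side $R$, where $R$ is a large multiple of $L$. Let $Q_i^+$ be the union of $Q_i$ and its eight neighbours. Suppose that $\operatorname{diam}K\ge s>2R$.

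The squares which meet $K$ form a finite set, connected through sides and corners. Its outer boundary is a connected set of $\ell\ge cs/R$ dual edges surrounding $x$. There are at most $C^\ell$ choices for this boundary, with $C$ absolute. Each of its edges separates a square $Q_i$ which meets $K$ from a square $Q_{i'}$ which does not. For each boundary, fix a set $X$ of at least $c\ell$ such pairs for which the $Q_i^+$ are disjoint.

If $K\cap Q_i^+$ has mass at most $AR$, then $Q_i$ contains a thin vertex. By Lemma 3.1, this happens for all pairs of a given $X'\subset X$ with probability at most $(C_AR^2e^{-c_AR})^{|X'|}$.

Now let $E$ be the event that, for all pairs in $X'$, the cluster $K$ avoids $Q_{i'}$ and has mass above $AR$ in $Q_i^+$. Set
$$f:=\frac\kappa R\sum_{(i,i')\in X'}\big(1_{Q_i^+}-9\cdot1_{Q_{i'}}\big).$$
Each summand has mean zero. For a small constant $\kappa>0$, independent of $R$, it is the divergence of a flow in $Q_i^+$ bounded by $c_0$. Corollary 2.2(b) and (1) give $\mu_D[e^{\langle f,h\rangle}]\le e^{C|X'|}$, with $C$ independent of $A$ and $R$. Averaging over the signs gives
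$$\mu_D[e^{\langle f,h\rangle}]=\mu_D\Big[\prod_{\text{clusters }K'}\cosh\sum_{z\in K'}f_z|h_z|\Big]\ge\tfrac12e^{\kappa A|X'|}\mu_D[E].$$

One of the two alternatives holds on at least half of $X$. Choose $A$ large, and then $R$ large. A union bound over the boundary and over $X'$ finishes the proof. ∎

**Proposition 3.3.** *On the slab, $G_D(r)\le Ce^{-cr}$, uniformly in $D$.*

*Proof.* Give the pair $(h,k)$ the weight $\prod_eW(n_e)/W(0)$, where $n:=\nabla h+kt_r$ and $k\in\mathbb Z$. Then $G_D(r)=\mathbb P[k=1]/\mathbb P[k=0]$, and Corollary 2.2 applies to $n$.

Let $R$ be the largest multiple of $L$ below $r/4$. Consider a $4\times4$ array of squares of side $R$, centred at the left end of the support of $t_r$, and remove the four central squares. On each of the twelve remaining squares, $n$ is a gradient. Their union contains $R$ concentric circuits in layer $o$. Let $F$ be the flow of strength $z\le c_0$ along each circuit, oriented so that $\langle F,n\rangle=zRk$.

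The restriction of $F$ to one square has divergence of size $O(z)$, supported on the boundary of that square. Only $O(R)$ edges join different squares. Corollary 2.2(b) and (1) therefore give $\mathbb Ee^{zRk}\le e^{Cz^2R}$. For small $z$ this yields $\mathbb P[k\ne0]\le2e^{-cR}$. ∎

*Proof of Theorem 1.* Lemma 5 gives $\beta_c>0$, and Proposition 3.3 bounds $G$.

Let $B$ be the ball of radius $\delta s+\rho$ about $x$, with $\delta$ small. Apply Corollary 2.2(a) to paths. It shows that $|h_z-h_x|\le s$ for all $z\in B$, except with probability $Ce^{-cs}$. If in addition $|h_x|>2s$, then all heights in $B$ have the same sign and exceed $s$ in absolute value. In that case either an edge of $B$ is closed, or the cluster of $x$ has diameter at least $\delta s$. By (W2) and Proposition 3.2, both events are exponentially unlikely. This proves the tail bound.

Averaging over the signs gives $\mu_D[h_xh_y]=\mu_D[|h_xh_y|\,1_{x\leftrightarrow y}]$. The covariance bound follows from Hölder's inequality.

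Finally, the measures $\mu_D$ are tight, and their characteristic functions are monotone in $D$ by Lemma 2.1. They therefore converge. The limit does not depend on the exhaustion, so it is translation invariant. ∎

## 4. Roughness in the deconfined regime (Theorem 2)

Assume that $a>0$. Unless stated otherwise, heights in this section are evaluated in layer $o$.

### 4.1. Free boundary conditions

We combine reflection positivity across axes and diagonals, as in the sliding-scale infrared bound of [AD21]. Let $S_1(k)$ be the limit in Lemma 2.3 for $O=h_{(1,0)}-h_0$ and $\mathbb L=\mathbb Z^2$. Thus $S_1(0)=a$. Let $S_d(k)$ be the limit for $O=h_{(1,1)}-h_0$ and the even sublattice.

**Lemma 4.1.** *For each $\kappa$, the functions $\theta\mapsto S_1(\theta,0)$ and $\theta\mapsto S_d(\frac\theta2+\kappa,\frac\theta2-\kappa)$ are nondecreasing on $[0,\pi]$.*

*Proof.* Work in a free strip of fixed width, divided into cells indexed by $m\in\mathbb Z$.

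- For $S_1$, the strip is horizontal and the cells are its columns. Let $Y_m$ be the sum of $O_x$ over column $m$.
- For $S_d$, the strip is $\{|x_1-x_2|\le b\}$ and cell $m$ is $\{x_1+x_2\in\{2m,2m+1\}\}$. Let $Y_m$ be the sum of $e^{i\kappa(x_1-x_2)}O_x$ over $\{x_1+x_2=2m\}$.

Cells are connected, and only consecutive cells interact. Let $\eta$ denote the heights in a cell modulo constants, and $w(\eta)$ the product of the weights inside the cell. Then $w$ is summable. The transfer matrix is $w(\eta)^{1/2}H(\eta,\eta')w(\eta')^{1/2}$, where $H$ is the weight of the edges between two cells, summed over their relative height. The kernel $H$ is positive and bounded.

The transfer matrix is thus Hilbert–Schmidt with positive entries. It remains Hilbert–Schmidt after inserting powers of $Y_m$. By Jentzsch's theorem it has a simple dominant eigenvalue. Hence the covariances of the $Y_m$ decay exponentially, uniformly in the length of the strip, and converge to a stationary sequence $c_j$. The limiting variance per cell of $\sum_me^{i\theta m}Y_m$ is $s(\theta)=\sum_jc_je^{i\theta j}$.

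For $l\in\{0,-1\}$, reflect in the line $\{x_1=l/2\}$ or $\{x_1+x_2=l\}$, respectively. This maps $Y_m$ to $-Y_{l-1-m}$. The measure is reflection positive. If the line passes through vertices, this follows by conditioning on their heights. If it bisects edges, it follows from $\hat W\ge0$.

Therefore $(-c_{m+m'+1})_{m,m'\ge0}$ and $(-c_{m+m'+2})_{m,m'\ge0}$ are positive semidefinite. By Stieltjes' theorem and the exponential decay, $-c_j=\int\lambda^{j-1}\pi(d\lambda)$ for $j\ge1$, where $\pi$ is a measure with compact support in $[0,1)$. It follows that
$$s(\theta)=c_0-2\int\frac{\cos\theta-\lambda}{1-2\lambda\cos\theta+\lambda^2}\,\pi(d\lambda).$$
The integrand increases with $\cos\theta$. Divide by the size of a cell and let the width tend to infinity. ∎

**Proposition 4.2.** *Item 1 of Theorem 2 holds.*

*Proof.* Let $N_j(k):=\sum_xe^{ik\cdot x}(h_{x+e_j}-h_x)$, summed over a large square $U$. Write $\approx$ for equality up to terms of variance $o(|U|)$. By Corollary 2.2(a), this covers boundary terms. Summing the circulations around plaquettes gives
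$$(1-e^{-ik_2})N_1(k)\approx(1-e^{-ik_1})N_2(k).$$
Apply this at $k=(\theta,0)$ with $0<\theta<\pi$, and at $k'=k+(\pi,\pi)$. We obtain
$$\sum_{x\text{ even}}e^{ik\cdot x}(h_{x+(1,1)}-h_x)\approx\tfrac12N_1(k)+\tfrac14(1-e^{-i\theta})N_2(k').$$
Lemma 4.1 and Corollary 2.2(a) now give $S_d(\theta,0)^{1/2}\ge\frac12\sqrt a-C\theta$. Hence $S_d(\theta,0)\ge a/16$ for $0<\theta\le\theta_0$. A second use of Lemma 4.1 yields
$$S_d(\tfrac\theta2+\kappa,\tfrac\theta2-\kappa)\ge a/16\qquad\text{whenever }0<2\kappa\le\theta\le\theta_0.$$

By Corollary 2.2(b), $\operatorname{Var}_\Lambda[h_x-h_y]$ decreases to a limit $\gamma(x-y)$. Write $h_{x+(r,r)}-h_x$ as a sum of $r$ diagonal increments. Parseval's identity and Fatou's lemma give
$$\gamma(r,r)\ge c\int_0^{\theta_0}\int_0^{\theta/2}\frac{\sin^2(r\theta/2)}{\sin^2(\theta/2)}\,d\kappa\,d\theta\ge c'\log r.$$
If $|x|=r$, then $(2r,2r)$ is a sum of four images of $x$ under symmetries of the square. Since $\sqrt\gamma$ is subadditive, $\gamma(x)\ge\gamma(2r,2r)/16$. ∎

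### 4.2. Zero boundary conditions

We must exclude that the free field is rough while the field with zero boundary conditions is flat.

**Proposition 4.3.** *Item 2 of Theorem 2 holds.*

*Proof.* By Corollary 2.2(c), it suffices to contradict the assumption that $\mu_D[h_x=0]\ge p>0$ for all $D$.

Work in $\Lambda_M$, and let $\partial$ be its outermost vertices in all layers. Let $\mathbf m$ be the product of $\mathbb P_{\Lambda_M}$ with counting measure on the additive constant. Thus $\mathbf m[h_x=0]=1$. The coupling of Section 2.3 applies to $\mathbf m$. Let $\mathcal K$ be the union of the clusters which meet $\partial$.

*Step 1: $\mathbf m[x\notin\mathcal K]\le1/p$.* Condition on $\mathcal K$ and on the configuration in it. The heights on $D:=\Lambda_M\setminus\mathcal K$ interact with $\mathcal K$ only through factors $W(|h_z|+|h_w|)$, with $z\in\mathcal K$ and $w\in D$. By (W3), their law is a mixture of measures with zero boundary conditions and smaller couplings on the boundary edges. By Corollary 2.2(c), each of these gives $\{h_x=0\}$ probability at least $p$. Hence $1\ge p\,\mathbf m[x\notin\mathcal K]$.

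*Step 2: distinct boundary clusters rarely touch.* Call an edge *dividing* if its endpoints have nonzero heights and lie in distinct clusters which meet $\partial$. Let $\mathcal N$ count the dividing edges. We claim that
$$\mathbf m[\mathcal N]\le CM^{3/2}\log M.\tag{2}$$
We adapt the argument of Aizenman, Kesten and Newman [AKN87]. Since signs are uniform, $\mathbf m[\mathcal N]=2\mathbf m[\mathcal N']$, where $\mathcal N'$ counts the dividing edges with equal signs at both ends.

Fix $h$. For $U\subset\partial$, let $X_U$ be the sum of $p_e-\omega_e$ over the edges which touch the cluster of $U$. Exploring this cluster shows that $X_U$ is the final value of a martingale with $O(M^2)$ bounded steps. There are $2^{O(M)}$ sets $U$. Azuma's inequality therefore gives $\mathbb E[\max_U|X_U|\mid h]\le CM^{3/2}$.

The boundary clusters can be split into two groups so that at least $\mathcal N'/2$ of the counted edges join different groups. Let $U$ be the trace of one group on $\partial$. Then $X_U+X_{\partial\setminus U}-X_\partial$ is the sum of $p_e$ over the edges between the groups, so it is at least $p_0\mathcal N'/2$. Hence $\mathbb E[\mathcal N'\mid h]\le CM^{3/2}$.

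It remains to sum over the additive constant. By Corollary 2.2(a), the range of $h$ has expected length at most $C\log M$. The constants which bring the range within $C'\log M$ of zero thus contribute at most $CM^{3/2}\log M$. If the range is at distance $j$ from zero, then by (W2) the expected number of closed edges is at most $CM^2e^{-cj}$. The other constants therefore contribute $O(1)$ when $C'$ is large. This proves (2).

*Step 3: conclusion.* Fix $r$ and let $y=x+(r,0)$. Proposition 4.2 gives $\mathbb E(h_x-h_y)^2\ge c\log r$, and Corollary 2.2(a) gives $\mathbb E(h_x-h_y)^4\le C\log^2r$. By Hölder's inequality and symmetry,
$$\mathbf m[h_x>0>h_y]=\mathbb E(h_x-h_y-1)^+\ge c\sqrt{\log r}-1.\tag{3}$$

Let $\Pi$ be the straight path from $x$ to $y$, assumed to avoid $\partial$. Let $\Omega$ be the oscillation of $h$ on $\Pi$ and its neighbours. The part of the event in (3) where $|h|$ exceeds $A$ on that set has measure at most $\mathbb E[\Omega1_{\Omega>A}]$. This is at most $1$ for some $A=A(r)$. By Step 1, the part where $x$ or $y$ lies outside $\mathcal K$ has measure at most $2/p$.

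On the remaining part, $x$ and $y$ lie in distinct boundary clusters. Modify $(|h|,\omega)$ as follows. Raise all zeros on $\Pi$ to $1$. Then open the edges of $\Pi$ in order, stopping just before two boundary clusters would merge. The next edge is now dividing. This map has boundedly many preimages and changes weights by a bounded factor, with bounds depending only on $r$. Hence
$$c\sqrt{\log r}-1\le1+\frac2p+C(r)\sum_{e\in\Pi}\mathbf m[e\text{ is dividing}].$$
Average over $x$, use (2), and let $M\to\infty$. The last term disappears, which is a contradiction for large $r$. ∎

## 5. String tension and continuity (Theorems 2 and 3)

Bounding a surface tension by an order parameter goes back to [BFL82]. Here we use the sign clusters of $s:=\frac12-h$ under $\mu_D$. They are defined as in Section 2.3, using the edges which meet $D$. The boundary values are now $s=\frac12$.

For the Wilson action, first replace each edge by $\lceil\beta\rceil$ edges in series, each with coupling $\beta/\lceil\beta\rceil$. This does not change the law at the original vertices. Let $V:=-\log W$ denote the potential of an edge. Its second difference $V''$ is then nonincreasing on $\{0,1,\dots\}$, since van Engelenburg and Lis [EL23] proved this for couplings at most $1$. For the Villain action, $V''$ is constant.

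The next lemma is the absolute-value FKG inequality of Lammers and Ott [LO24], in the form that we need.

**Lemma 5.1.** *The percolation $\omega$ associated with $s$ is positively associated.*

*Proof.* Write $u=|s_x|$ and $v=|s_y|$. The weight of the edge $xy$ is $\exp(-A+B\operatorname{sign}(s_xs_y))$, where
$$A=\tfrac12\big(V(u+v)+V(u-v)\big),\qquad B=\tfrac12\big(V(u+v)-V(u-v)\big)\ge0.$$
The coupling $B$ increases in $u$ and in $v$. The mixed differences of $-A$ and of $B$ are $\frac12(V''(u-v)\mp V''(u+v+1))$, and both are nonnegative.

By Griffiths' inequalities, the logarithm of the Ising partition function has nonnegative first and second derivatives in the couplings $B$. Hence $|s|$ satisfies the FKG lattice condition. Given $|s|$, the law of $\omega$ is an FK-Ising measure. It is positively associated and increases with $|s|$. ∎

*Proof of Theorem 2.* Items 1 and 2 are Propositions 4.2 and 4.3.

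For Item 3, take $D=[0,r)\times[-r,r]$. Adding $1_{\{x_2\ge1\}}$ to $h$ turns $t_r$ into a boundary condition. For $s$, this boundary condition is $-\frac12$ on $\{x_2\ge1\}$ and $\frac12$ on $\{x_2\le0\}$. Flipping the clusters attached to the upper part shows that $G_D(r)$ is the $\mu_D$-probability that the two parts of the boundary are not connected.

Any such connection visits a vertex $z\in D$ with $z_2=0$. By the sign symmetry,
$$\mu_D[z\leftrightarrow D^c]=\mu_D[\operatorname{sign}s_z]=\mu_D[h_z\le0]-\mu_D[h_z\ge1]=\mu_D[h_z=0].$$
Lemma 5.1 therefore gives
$$G(r)\ge G_D(r)\ge\prod_{z\in D,\ z_2=0}\big(1-\mu_D[h_z=0]\big).$$
By Corollary 2.2(c) and Item 2, the factors are bounded away from zero, and they tend to $1$ as the distance from $z$ to $D^c$ grows. The product is thus $e^{-o(r)}$. Moreover $G(r)\le1$, because $\hat W\ge0$.

It remains to show that $\beta_c<\infty$. Constrain all layers to agree, which decreases variances. For the Villain action, we obtain a planar discrete Gaussian model. Its variance is unbounded for large $\beta$ [FS81].

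For the Wilson action, follow [AHPS21, EL23]. Split every edge within a layer into two edges with coupling $\beta/2$. Constrain the heights at $x+e_1/2$ and $x+e_2/2$ to agree. The result is a model on the hexagonal lattice with convex potentials, and these satisfy $V(1)\le V(0)+\log2$ for large $\beta$. By [Lam22a], such a model has no translation-invariant Gibbs measure. Its variance is therefore unbounded, since otherwise the monotone limit of the measures with zero boundary conditions would be such a Gibbs measure.

In both cases, Theorem 1 shows that $\beta\ge\beta_c$. ∎

*Proof of Theorem 3.* Let $\Phi$ be the product of $W(\nabla_eh+1)/W(\nabla_eh)$ over the support of $t_r$, so that $G_D(r)=\mu_D[\Phi]$. Let $\Phi'$ be its reflection in $\{x_1=-\frac12\}$. For symmetric $D$, reflection positivity gives $\mu_D[\Phi\Phi']\ge\mu_D[\Phi]^2$. In the limit, $G(2r)\ge G(r)^2$. Iterating gives, for all $r$ and $D$,
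$$\sigma(\beta)\le-\tfrac1r\log G(r)\le-\tfrac1r\log G_D(r).$$
The right-hand side is continuous in $\beta$. At $\beta_c$ it can be made arbitrarily small, by Theorem 2. Hence $\sigma(\beta)\to0$ as $\beta\uparrow\beta_c$.

For $\beta<\beta_c$, reflection positivity through vertices and through edges shows that $\Gamma(r):=\mu[h_{(0,0)}h_{(r,0)}]$ is log-convex. Therefore $\xi^{-1}\le-\log(\Gamma(1)/\Gamma(0))$. By Corollary 2.2(a), the difference $\Gamma(0)-\Gamma(1)$ stays bounded. On the other hand, $\Gamma(0)\ge\mu_D[h_{(0,0)}^2]$ for every $D$, so Theorem 2 implies that $\Gamma(0)\to\infty$ as $\beta\uparrow\beta_c$. Hence $\xi\to\infty$. ∎

# Part 2. Proof of the locking lemma

## 6. A finite-size criterion

### 6.1. Linked models

Partition a box into rectangles. A *seam* is a set of $L$ parallel nearest-neighbour edges in layer $o$. It joins an interval $I$ on the side of one piece to the facing interval $I'$ of another piece. Choose seams which connect all the pieces.

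Introduce a variable $n_e$ for each edge between different pieces. The free measure imposes $n_e=\nabla_eh$ on these edges. Replace those constraints by the factor
$$\prod_{\text{seams}}\exp\Big(-\lambda\big(h(I')-h(I)-S\big)^2\Big),\qquad S:=\frac1L\sum_{e\in\text{seam}}n_e,$$
where $\lambda>0$. We call the result the *linked model*.

By Lemma 2.1, the linked model has larger Laplace transforms and smaller characteristic functions than the free measure. Before weighting by the displayed factor, the pieces carry independent free fields with arbitrary integer offsets. Each $S$ is then an average of $L$ independent variables with weight $W$.

### 6.2. Stiff boxes lock to the integers

**Lemma 6.1.** *Fix $K$. Consider a free rectangle with sides between $L$ and $KL$, and two intervals $I,I'$ of length at least $L$ on its sides. Then $h(I)-h(I')=\langle F,n\rangle$ for a flow with $\|F\|_\infty\le C_K/L$. If $a=0$, the variance of this difference tends to zero as $L\to\infty$.*

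*Proof.* It suffices to compare $h(I)$ with the average over the rectangle. Transport the uniform measure on $I$ perpendicularly to $I$, so that it becomes uniform on a band. Then transport it parallel to $I$, so that it becomes uniform on the rectangle.

The resulting flow is bounded by $C/L$. Away from the two lines through the endpoints of $I$, it varies by $O(L^{-2})$ between neighbouring parallel edges. Cut the rectangle into squares of side $\ell$. Up to a flow of squared norm $C(1/\ell+\ell/L)$, we may take $F$ constant in each direction on each square, and zero between squares.

By Corollary 2.2(a) and (b), the variance is at most $C(a_\ell+1/\ell+\ell/L)$. Let $L\to\infty$, and then $\ell\to\infty$. ∎

Define
$$g_L:=\mathbb E_{\Lambda_L}\cos\big(2\pi h(\text{left side})\big).$$
This does not depend on the additive integer. Dropping all constraints bounds $g_L$ below by a product of values of $\hat W/\hat W(0)$, so $g_L>0$.

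**Proposition 6.2.** *If $a=0$, then $\limsup_Lg_L=1$.*

*Proof.* Split $\Lambda_{KL}$ into a column of $K$ squares of side $L$ on the right, and the remaining rectangle $R$. Link each square to $R$ along the left side of the square. Let $s$ be the average of $h$ on the left side of $R$. Let $s_1,\dots,s_K$ be its averages on the intervals of $R$ which face the squares.

Sum out one square, its offset and its seam. By Poisson summation, this leaves a factor proportional to $\Theta(s_j)$, where
$$\Theta(u):=1+2\sum_{m\ge1}q^{m^2}z_m\cos2\pi mu>0,\qquad q:=e^{-\pi^2/\lambda}.$$
Here $z_m\in[0,1]$ is the product of $\mathbb E_{\Lambda_L}\cos(2\pi mh(\text{left side}))$ and $\mathbb E\cos2\pi mS$. In particular, $z_1=(1-o(1))g_L$. Comparison with the linked model gives, for every $q\in(0,1)$,
$$g_{KL}\ge\frac{\mathbb E_R\big[\cos(2\pi s)\prod_j\Theta(s_j)\big]}{\mathbb E_R\big[\prod_j\Theta(s_j)\big]}.\tag{4}$$
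By Lemma 2.1, every term in the Fourier expansion of the numerator and of the denominator is nonnegative. By Lemma 6.1, $s_j-s\to0$ in probability for fixed $K$.

*Step 1: growth.* Take $K=128$ and $q=\min(\frac18,\frac1{256g_L})$, so that $Kqg_L=\min(16g_L,\frac12)$. The numerator of (4) is at least
$$qz_1\sum_j\mathbb E_R\cos2\pi(s-s_j)=(1-o(1))Kqg_L.$$
The denominator is at most $\Theta(0)^K\le\exp(2Kqg_L+3Kq^4)\le e^{1.1}<4$. For all large $L$, therefore,
$$g_{128L}\ge\min(4g_L,\tfrac18).$$
It follows that $g_L\ge\frac18$ along a sequence tending to infinity.

*Step 2: locking.* Take $q=\frac18$, and pass to a subsequence along which every $z_m$ converges. Then $\Theta$ converges uniformly to a function $\Theta_\infty\geq0$. Its Fourier coefficients are nonnegative and the first one is positive, so it is maximal only at the integers.

For fixed $K$, we may replace $\prod_j\Theta(s_j)$ in (4) by $\Theta_\infty(s)^K$, with an error $o(1)$. Keeping only the constant Fourier coefficient gives $\mathbb E_R[\Theta_\infty(s)^K]\ge\int_0^1\Theta_\infty^K\geq1$. Along the subsequence, for $0<\delta<\frac14$, we thus have
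$$\liminf g_{KL}\ge\cos2\pi\delta-\frac{2\max_{[\delta,1-\delta]}\Theta_\infty^K}{\int_0^1\Theta_\infty^K}.$$
Let $K\to\infty$, and then $\delta\to0$. ∎

### 6.3. The criterion

Let $\eta,\eta'$ be independent samples of $\mathbb P_{\Lambda_L}$. Choose their additive integers so that their averages on the left side lie in $[-\frac12,\frac12)$. With $S$ independent of both, let $\zeta$ be either
$$\eta'(\text{left})-\eta(\text{right})-S\qquad\text{or}\qquad\eta'(\text{bottom})-\eta(\text{top})-S.$$
Define
$$U:=\sum_{m\in\mathbb Z}e^{|m|}\,\big|e^{-\lambda(m+\zeta)^2}-1_{m=0}\big|.$$
Let $\varepsilon_0>0$ be a small absolute constant, fixed in Section 7. The *finite-size criterion* holds at $\beta$ if there are $L$ and $\lambda\ge1$ such that $(\mathbb EU^5)^{1/5}<\varepsilon_0$ for both choices of $\zeta$.

**Proposition 6.3.** *The criterion holds on an open set of $\beta$. It holds for small $\beta$, and it holds whenever $a(\beta)=0$.*

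*Proof.* We have $U\le Ce^{|\zeta|}$. Openness follows by dominated convergence, with $L$ and $\lambda$ fixed.

Suppose that $\zeta\to0$ in probability, with bounded exponential moments. Then $(\mathbb EU^5)^{1/5}$ tends to $\sum_{m\ne0}e^{|m|-\lambda m^2}$, which is below $\varepsilon_0$ for large $\lambda$.

This applies with $L=1$ as $\beta\to0$, since then $\zeta=-S$. If $a=0$, it applies along a sequence of lengths with $g_L\to1$. Indeed, $\eta(\text{left})\to0$ in probability along that sequence, and Lemma 6.1 extends this to the other sides. The exponential moments are bounded by Corollary 2.2(a). ∎

## 7. Proof of Lemma 5

**Proposition 7.1.** *If the criterion holds with length $L$, then (1) holds.*

*Proof.* *Step 1: polymers.* Split $\Lambda_{ML}$ into blocks of side $L$, indexed by $i\in\{0,\dots,M-1\}^2$. Link every pair $b=ij$ of adjacent blocks, and call $b$ a *bond*. It suffices to prove (1) in this linked model.

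On block $i$, write $h=k_i+\eta_i$, with $k_i\in\mathbb Z$ and $\eta_i$ normalised as in Section 6.3. Set $m_b:=k_j-k_i$, and let $\bar F_b$ be the total flow from block $i$ to block $j$. The expectation of $e^{z\langle f,h\rangle}$ is $\Xi(z)/\Xi(0)$, where
$$\Xi(z):=\sum_me^{z\langle\bar F,m\rangle}\,\mathbb E\Big[\prod_ie^{z\langle f,\eta_i\rangle}\prod_be^{-\lambda(m_b+\zeta_b)^2}\Big].$$
The sum runs over integer fields $m$ with zero circulation around each plaquette of the grid of blocks. Under $\mathbb E$, the $\eta_i$ and the seam averages are independent.

Write the factors as $1+u_i$ and $1_{m_b=0}+u_b$, and expand the products. Call blocks and bonds *cells*. Two cells are adjacent if their centres are at distance at most $1$, in units of $L$. A *polymer* is a connected set of cells. Nonadjacent cells share no random variable and no plaquette. Therefore $\Xi(z)$ is the partition function of mutually nonadjacent polymers, with activities
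$$w_\gamma(z):=\sum_{m=0\text{ off }\gamma}e^{z\langle\bar F,m\rangle}\,\mathbb E\prod_{c\in\gamma}u_c.$$
Here $m$ again has zero circulation.

*Step 2: bounds on the activities.* Let $H(\gamma)$ be the union of the blocks within distance $2|\gamma|$ of $\gamma$, and set $\varphi(\gamma):=\sum_{x\in H(\gamma)}|f_x|$. We claim that, for small $c_0$,
$$|w_\gamma(z)|\le\varepsilon_0^{|\gamma|}\qquad\text{for all complex }z\text{ with }|z|\le\max\big(2,c_0/\varphi(\gamma)\big).\tag{5}$$

First, $|\langle\bar F,m\rangle|\le Cc_0\|m\|_1$. Second, $m$ has a primitive $k$ which is bounded by $\|m\|_1$ and vanishes off $H(\gamma)$. To see this, consider the smallest rectangle of blocks containing $\gamma$. If its complement in the box is nonempty and connected, take $k=0$ there. Otherwise the rectangle crosses the box, and $H(\gamma)$ is the whole box. Consequently,
$$|\langle\bar F,m\rangle|=|\langle f,k\rangle|\le\varphi(\gamma)\|m\|_1.$$
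In the disc of (5), the two estimates give $|z\langle\bar F,m\rangle|\le\|m\|_1$. The sum over $m_b$ is thus bounded by a copy of $U$.

In the same disc, $|z\langle f,\eta_i\rangle|\le Cc_0\max|\eta_i|$ for each block $i$ of $\gamma$. Hence $u_i$ has $L^5$ norm at most $\varepsilon_0$ when $c_0$ is small. The cells split into five classes of independent variables: the blocks, and the horizontal and vertical bonds of each parity. Hölder's inequality proves (5).

*Step 3: summation.* We use the cluster expansion ([KP86]; see [FV17, Chapter 5]). If $\varepsilon_0$ is small enough, then for $|z|\le2$,
$$\log\Xi(z)=\sum_\Gamma w_\Gamma(z),\qquad w_\Gamma:=\alpha(\Gamma)\prod_{\gamma\in\Gamma}w_\gamma.$$
The sum runs over connected multisets of polymers, and the coefficients $\alpha(\Gamma)$ are combinatorial. Write $|\Gamma|:=\sum_{\gamma\in\Gamma}|\gamma|$ and $b_\Gamma:=|\alpha(\Gamma)|\varepsilon_0^{|\Gamma|}$. Then $\sum_{\Gamma\ni c}b_\Gamma e^{|\Gamma|}\le1$ for every cell $c$.

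Let $H(\Gamma)$ be the union of the sets $H(\gamma)$, and define $\varphi(\Gamma)$ accordingly. By (5), we have $|w_\Gamma|\le b_\Gamma$ on the disc of radius $\max(2,c_0/\varphi(\Gamma))$. Cauchy's estimates and the Cauchy–Schwarz inequality give
$$|w_\Gamma(1)+w_\Gamma(-1)-2w_\Gamma(0)|\le\frac{3b_\Gamma\varphi(\Gamma)^2}{c_0^2}\le Cb_\Gamma|\Gamma|^2\sum_{x\in H(\Gamma)}f_x^2.$$
If $x\in H(\Gamma)$, then $\Gamma$ has a cell within distance $2|\Gamma|$ of the block of $x$. The sum over $\Gamma$ is therefore at most $C\|f\|_2^2\sum_jj^4e^{-j}$. The linked model is symmetric under a global change of sign, so $\Xi(1)=\Xi(-1)$. We conclude that $\log(\Xi(1)/\Xi(0))\le C\|f\|_2^2$. ∎

*Proof of Lemma 5.* Suppose that (1) holds. Apply it to a small constant horizontal flow in any one layer of $\Lambda_{ML}$. The divergence is supported on two sides of the square, and we obtain $a_{ML}\le C/M$ for that layer.

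By Propositions 6.3 and 7.1, the condition $a=0$ is therefore equivalent both to the criterion and to (1), and it does not depend on $o$. Proposition 6.3 gives the remaining statements. ∎

# Part 3. Extension to finite-range interactions

## 8. Proof of Theorem 4

We use the following result of [OAI26, Sections 2–3]. In the free box of side $m$, the variance of
$$X_m:=\frac1m\sum_{\text{edges }xy}(y_1-x_1)(h_y-h_x)$$
converges as $m\to\infty$. The limit is positive if and only if $\sup_D\mu_D[h_0^2]=\infty$.

Write each increment $h_y-h_x$ as a sum of nearest-neighbour increments along a path, chosen in a translation-invariant way. By the symmetry of $J$, the vertical contributions cancel away from the boundary. Hence $X_m$ is a fixed positive multiple of $h(\text{right side})-h(\text{left side})$, plus $O(m)$ boundary terms with coefficients $O(1/m)$. By Corollary 2.2(a), the boundary terms have variance $O(1/m)$.

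The hypothesis of Theorem 4 therefore implies that $a=0$. Lemma 5, Proposition 3.2, and the tail and covariance bounds of Theorem 1 were all proved with the additional edges present. The theorem follows. ∎

## References

[AD21] M. Aizenman and H. Duminil-Copin. Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models. *Ann. of Math.* 194 (2021).

[AHPS21] M. Aizenman, M. Harel, R. Peled and J. Shapiro. Depinning in integer-restricted Gaussian fields and BKT phases of two-component spin models. arXiv:2110.09498.

[AKN87] M. Aizenman, H. Kesten and C. M. Newman. Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation. *Comm. Math. Phys.* 111 (1987).

[BCGP15] O. Borisenko, V. Chelnokov, M. Gravina and A. Papa. Deconfinement and universality in the 3D U(1) lattice gauge theory at finite temperature: study in the dual formulation. arXiv:1507.00833.

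[BFL82] J. Bricmont, J.-R. Fontaine and J. L. Lebowitz. Surface tension, percolation, and roughening. *J. Stat. Phys.* 29 (1982).

[BPR24] R. Bauerschmidt, J. Park and P.-F. Rodriguez. The Discrete Gaussian model, I. *Ann. Probab.* 52 (2024).

[BS83] C. Borgs and E. Seiler. Lattice Yang–Mills theory at nonzero temperature and the confinement problem. *Comm. Math. Phys.* 91 (1983).

[CNPV19] M. Caselle, A. Nada, M. Panero and D. Vadacchino. Conformal field theory and the hot phase of three-dimensional U(1) gauge theory. arXiv:1903.00491.

[DEG26] P. Dario, D. van Engelenburg and C. Garban. The impact of disorder and non-convex interactions on delocalisation of height functions. arXiv:2604.24743.

[EL23] D. van Engelenburg and M. Lis. An elementary proof of phase transition in the planar XY model. *Comm. Math. Phys.* 399 (2023).

[FS81] J. Fröhlich and T. Spencer. The Kosterlitz–Thouless transition in two-dimensional abelian spin systems and the Coulomb gas. *Comm. Math. Phys.* 81 (1981).

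[FV17] S. Friedli and Y. Velenik. *Statistical Mechanics of Lattice Systems.* Cambridge University Press, 2017.

[Gin70] J. Ginibre. General formulation of Griffiths' inequalities. *Comm. Math. Phys.* 16 (1970).

[GM82] M. Göpfert and G. Mack. Proof of confinement of static quarks in 3-dimensional U(1) lattice gauge theory for all values of the coupling constant. *Comm. Math. Phys.* 82 (1982).

[HW74] P. Hartman and G. S. Watson. "Normal" distribution functions on spheres and the modified Bessel functions. *Ann. Probab.* 2 (1974).

[KP86] R. Kotecký and D. Preiss. Cluster expansion for abstract polymer models. *Comm. Math. Phys.* 103 (1986).

[Lam22a] P. Lammers. Height function delocalisation on cubic planar graphs. *Probab. Theory Related Fields* 182 (2022).

[Lam22b] P. Lammers. A dichotomy theory for the height functions of the BKT transition. arXiv:2211.14365.

[LO24] P. Lammers and S. Ott. Delocalisation and absolute-value-FKG in the solid-on-solid model. *Probab. Theory Related Fields* 188 (2024).

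[OAI26] OpenAI. BKT universality for height and planar spin fields. Preprint, 24 September 2026, github.com/openai/math.

[Par81] N. Parga. Finite temperature behavior of topological excitations in lattice compact QED. *Phys. Lett. B* 107 (1981).

[Pol77] A. M. Polyakov. Quark confinement and topology of gauge theories. *Nucl. Phys. B* 120 (1977).

[RS17] O. Regev and N. Stephens-Davidowitz. An inequality for Gaussians on lattices. *SIAM J. Discrete Math.* 31 (2017).

[She05] S. Sheffield. Random surfaces. *Astérisque* 304 (2005).

[SY82] B. Svetitsky and L. G. Yaffe. Critical behavior at finite-temperature confinement transitions. *Nucl. Phys. B* 210 (1982).

[Tom26] T. S. Tomar. Area law for three-dimensional U(1) lattice gauge theory with the Wilson action at every coupling. arXiv:2611.38488.
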